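\documentclass[1p,number,times]{elsarticle}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\newcommand{\ad}{\overline{\rm d}}
\newcommand{\ITM}{{\rm ITM}}
\newcommand{\cP}{\mathcal P}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newtheorem{conjecture}[problem]{Conjecture}
\newproof{proof}{Proof}
\newproof{potmain}{Proof of Theorem~\ref{thm:main}}
\newproof{potchi}{Proof of Theorem~\ref{thm:chi}}

\begin{document}
\begin{frontmatter}
\title{From weakly $\chi_p$-bounded classes to bounded flip-width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Toru\'nczyk conjectured that a class of graphs has bounded flip-width whenever all
its weakly sparse first-order transductions have bounded expansion, and asked
whether classes with bounded flip-width are $\chi$-bounded. We prove the conjecture
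and answer the question affirmatively. As for weakly $\chi_p$-bounded classes, the
deciding structures are induced subdivisions: a class has bounded flip-width if and
only if it does not transduce the $1$-subdivisions of graphs with unbounded average
degree. Equivalently, all its transductions are $\chi$-bounded, or all have linear
neighborhood complexity. As an application, the graphs $G$ of such a class can be
colored with $2^{O(\omega(G))}$ colors in polynomial time, with no decomposition
given as input.
\end{abstract}
\end{frontmatter}

\section{Introduction}
Flip-width was defined by Toru\'nczyk in 2023 \cite{Tor} through a pursuit game,
with the aim of extending bounded expansion \cite{Sparsity} to dense graphs. Classes
with bounded expansion and classes with bounded twin-width have bounded flip-width.
The property is preserved by first-order transductions, and it coincides with
bounded expansion on \emph{weakly sparse} classes, those that exclude some $K_{t,t}$
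as a subgraph.

There is also a purely logical way to extend bounded expansion. Its \emph{dense
analog} \cite{GPT,BNOS} consists of the classes whose weakly sparse transductions
all have bounded expansion. By the facts just recalled, it contains every class with
bounded flip-width. The converse was conjectured.

\begin{conjecture}[Toru\'nczyk \cite{Tor}]
\label{conj:fw}
If every weakly sparse transduction of a class $\mathscr C$ has bounded expansion,
then $\mathscr C$ has bounded flip-width.
\end{conjecture}

The same paper raises the question of coloring.

\begin{problem}[Toru\'nczyk \cite{Tor}]
\label{pb:chi}
Is every class with bounded flip-width $\chi$-bounded?
\end{problem}

The answer is known to be positive for classes with bounded twin-width \cite{TWW3}
and for transductions of bounded expansion classes \cite{SBE}. Bonamy and Geniet
\cite{BG} extended both results to the classes with bounded merge-width of Dreier
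and Toru\'nczyk \cite{DT}, and showed that these have linear neighborhood
complexity. The three proofs start from a decomposition of the graph, and the
hypotheses of Conjecture~\ref{conj:fw} and Problem~\ref{pb:chi} do not provide one.
For the wider family of monadically dependent classes, Dreier, M\"ahlmann, McCarty,
Pilipczuk and Toru\'nczyk \cite{DMMPT} obtained almost linear neighborhood
complexity and radius-$1$ merge-width $n^{o(1)}$; for model checking on these
classes see \cite{DMT}. Factors $n^{o(1)}$ are unavoidable in that setting, whereas
here we need constants.

Our starting point is the work of Jiang, Ne\v set\v ril and Ossona de Mendez
\cite{JNO}. They test a class $\mathscr C$ on the classes $\ITM_r^e(\mathscr C)$ of
graphs whose $r$-subdivision is an induced subgraph of a member of $\mathscr C$.
However dense $\mathscr C$ is, these test classes are monotone for $r\geq1$, and
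they are transductions of $\mathscr C$. It is proved in \cite{JNO} that a hereditary
class is weakly $\chi_p$-bounded for all $p$ exactly when it is $\chi$-bounded and
each test class has bounded average degree. The first condition cannot be dropped:
segment intersection graphs have planar test classes and are not $\chi$-bounded
\cite{Pawlik}. We show that the picture changes when the test is applied to all
transductions. Then $r=1$ suffices, $\chi$-boundedness comes for free, and the
classes that pass the test are those with bounded flip-width.

\begin{theorem}
\label{thm:main}
For a class $\mathscr C$ of graphs the following are equivalent:
\begin{enumerate}[\rm (i)]
\item\label{m:fw} $\mathscr C$ has bounded flip-width;
\item\label{m:be} every weakly sparse transduction of $\mathscr C$ has bounded
expansion;
\item\label{m:itm} $\ad(\ITM_1^e(\mathscr D))<\infty$ for every transduction
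$\mathscr D$ of $\mathscr C$;
\item\label{m:lin} every transduction of $\mathscr C$ has linear neighborhood
complexity;
\item\label{m:chi} every transduction of $\mathscr C$ is $\chi$-bounded;
\item\label{m:chip} every hereditary transduction of $\mathscr C$ is weakly
$\chi_p$-bounded for all $p$.
\end{enumerate}
\end{theorem}

This proves Conjecture~\ref{conj:fw} and solves Problem~\ref{pb:chi}. It also turns
into a characterization the result of \cite{JNO} that transductions of bounded
expansion classes are weakly $\chi_p$-bounded. The binding function is single
exponential.

\begin{theorem}
\label{thm:chi}
If $\mathscr C$ satisfies condition \eqref{m:itm}, in particular if $\mathscr C$ has
bounded flip-width, then there is a constant $C$ such that
$\chi(G)\leq C^{\,\omega(G)-1}$ for every $G\in\mathscr C$.
\end{theorem}

In Section~\ref{sec:sparse} we deduce from condition \eqref{m:itm} that the
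incidence graph of two definable equivalence relations is sparse, and then that
neighborhood complexity is linear. In Section~\ref{sec:hier} we turn such linear
bounds into a decomposition: a chain of vertex sets along which each neighborhood is
approximated up to a bounded number of classes. We use the chain to prove
Theorem~\ref{thm:chi} in Section~\ref{sec:chi} and Theorem~\ref{thm:main} in
Section~\ref{sec:fw}. Section~\ref{sec:ex} contains two applications.

\section{Definitions and notations}
\label{sec:prelim}
Graphs are finite and simple. We write $N(u)$ for the open neighborhood of $u$,
$\ad(G)$ for the average degree of $G$, and $\ad(\mathscr C)$ for its supremum over
a class. The graph $H^{(r)}$ arises from $H$ by subdividing each edge exactly $r$
times, and $\ITM_r^e(\mathscr C)$ is the class of all $H$ such that $H^{(r)}$ is an
induced subgraph of a graph in $\mathscr C$. Let ${\rm TM}_r(G)$ consist of the
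graphs that have, as a subgraph of $G$, a subdivision with at most $r$ new vertices
per edge. A class $\mathscr C$ has \emph{bounded expansion} if
$\ad({\rm TM}_r(\mathscr C))<\infty$ for all $r$.

A class is \emph{$\chi$-bounded} if $\chi$ is bounded by a function of $\omega$ on
the induced subgraphs of its members. The invariant $\chi_p(G)$ is the least number
of colors in a vertex coloring in which any $i\leq p$ colors induce a subgraph of
tree-depth at most $i$. A hereditary class is \emph{weakly $\chi_p$-bounded} if
$\chi_p(G)$ is bounded on it by a function of $\omega({\rm TM}_{p-1}(G))$. For $p=1$
this is $\chi$-boundedness.

A \emph{marked graph} is a graph with some unary predicates, called marks. Formulas
are first-order formulas in the language of marked graphs. A pair of formulas
$(\nu(x),\eta(x,y))$, with $\eta$ symmetric, produces from a marked graph the graph
whose vertices are those satisfying $\nu$, two distinct vertices being adjacent if
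they satisfy $\eta$. A class $\mathscr D$ is a \emph{transduction} of $\mathscr C$
if one such pair produces every graph of $\mathscr D$ from a marking of a graph of
$\mathscr C$. This relation is transitive. The hereditary closure of $\mathscr C$
and the classes $\ITM_r^e(\mathscr C)$ are transductions of $\mathscr C$.

A \emph{$k$-flip} of $G$ is obtained by partitioning $V(G)$ into at most $k$ parts
and complementing the adjacency between some pairs of parts, possibly equal. In the
\emph{flipper game} with radius $r$ and width $k$, we set $G_0=G$ and the runner
chooses a vertex $v_0$. In round $j\geq 1$ the flipper announces a $k$-flip $G_j$ of
$G$. The runner then moves from $v_{j-1}$ to a vertex $v_j$ along a path of length
at most $r$ in $G_{j-1}$. The flipper wins when $v_j$ is isolated in $G_j$. A class
has \emph{bounded flip-width} if for each $r$ there is a $k$ for which the flipper
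wins on all its members.

For $Z\subseteq V(G)$, let $\cP(Z)$ be the partition of $V(G)$ according to the
\emph{trace} $N(u)\cap Z$. A class has \emph{linear neighborhood complexity} if
there is a $c$ such that $|\cP(Z)|\leq c(|Z|+1)$ for all its members and all $Z$.

We rely on the following results.

\begin{lemma}[{\cite[Theorem 3]{JNO}}]
\label{lem:JNO}
A hereditary class $\mathscr C$ is weakly $\chi_p$-bounded for all $p$ if and only
if $\mathscr C$ and the classes $\ITM_r^e(\mathscr C)$, $r\geq1$, are all
$\chi$-bounded.
\end{lemma}

\begin{lemma}[\cite{Tor}]
\label{lem:Tor}
Transductions of a class with bounded flip-width have bounded flip-width. A weakly
sparse class with bounded flip-width has bounded expansion.
\end{lemma}

\begin{lemma}[\cite{Dvorak,Rodl}]
\label{lem:DR}
For every $k$, each graph with large enough average degree contains as a subgraph
the $1$-subdivision of a graph with chromatic number at least $k$, and each graph
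with large enough chromatic number has a triangle-free subgraph with chromatic
number at least $k$.
\end{lemma}

\begin{lemma}[\cite{HLW}]
\label{lem:HLW}
In a finite family $\mathcal F$ of sets with VC-dimension at most $d$, at most
$d|\mathcal F|$ unordered pairs of sets differ in exactly one element.
\end{lemma}

\section{Transduction-sparse classes of graphs}
\label{sec:sparse}

\begin{definition}
A class is \emph{transduction-sparse} if it satisfies condition \eqref{m:itm} of
Theorem~\ref{thm:main}.
\end{definition}

Transductions of such a class are again transduction-sparse. In this section
$\mathscr C$ is transduction-sparse, marked graphs are markings of members of
$\mathscr C$, and constants depend only on $\mathscr C$ and on the formulas
involved.

The first lemma is where the test of \cite{JNO} enters. An incidence between two
equivalence classes is witnessed by a vertex, which can serve as a subdivision
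vertex and can be kept or discarded at will.

\begin{lemma}
\label{lem:meet}
For all formulas $\varphi_1(x,y),\varphi_2(x,y)$ there is a constant $b$ with the
following property. If $\varphi_1$ and $\varphi_2$ define equivalence relations with
$n_1$ and $n_2$ classes on a set $Y$ of vertices of a marked graph, then their
intersection has at most $b(n_1+n_2)$ classes on $Y$.
\end{lemma}
\begin{proof}
Let $H$ be the bipartite graph that has the $\varphi_1$-classes on one side and the
$\varphi_2$-classes on the other, two classes being adjacent if they meet. We have
to bound $|E(H)|$. For each edge $e$, choose a vertex $y_e$ in the corresponding
intersection. These vertices are distinct.

Delete from $H$ vertices of degree at most $1$ as long as possible. We may assume
that the remaining graph $H'$ is not empty. By Hall's theorem we can assign to each
vertex $A$ of $H'$ an incident edge $e(A)$ of $H'$, injectively. Let $H''$ be $H'$
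without these edges. Then $|E(H)|\leq|E(H'')|+2(n_1+n_2)$.

Add three marks. For $i=1,2$, the $i$th mark is put on the vertices $y_{e(A)}$ with
$A$ a $\varphi_i$-class in $H'$. The third is put on the vertices $y_e$ with
$e\in E(H'')$. Keep only the vertices with one of these marks, and join a vertex $x$
with the $i$th mark to a vertex $y$ with the third mark when $\varphi_i(x,y)$ holds.
The result is the $1$-subdivision of $H''$. It is produced by a fixed pair of
formulas, so $\ad(H'')$ is bounded by a constant.
\qed\end{proof}

The \emph{$\varphi$-trace} of a vertex $u$ on a set $X$ is
$\{x\in X\mid\varphi(u,x)\}$. The next proof lowers the VC-dimension by means of
pairs of traces that differ in one element, an idea taken from \cite{DMMPT}. We
avoid logarithmic losses by starting from an extremal set and using
Lemma~\ref{lem:meet} to show that it shrinks only by a constant factor.

\begin{lemma}
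\label{lem:linear}
For every formula $\varphi(x,y)$ there is a constant $c$ such that, in every marked
graph, there are at most $c|X|$ distinct $\varphi$-traces on each non-empty set $X$.
\end{lemma}
\begin{proof}
In this proof, trace means $\varphi$-trace. Suppose the traces shatter a set $X$ of
size $m$. For each pair in $X$ choose a vertex whose trace on $X$ is that pair, and
discard the chosen vertices that lie in $X$. After marking $X$ and the remaining
chosen vertices, a fixed pair of formulas produces the $1$-subdivision of a graph
with $m$ vertices and at least $\binom m2-m$ edges. Hence the traces have
VC-dimension at most a constant $d\geq1$.

Fix a marked graph. Let $\gamma$ be the maximum, over non-empty sets $X$, of the
number of traces on $X$ divided by $|X|$. Let $X$ attain it and let $n=|X|$.
Assuming that $\gamma$ exceeds a suitable constant, we construct for $k=0,\dots,d$ a
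set $X_k\subseteq X$, a set $Y_k$ of vertices and an equivalence relation $\sim_k$
on $Y_k$. This relation is defined by a fixed formula after adding marks, and for
some constants $\varepsilon_k,c_k>0$:
\begin{enumerate}[\rm (a)]
\item $|Y_k|\geq\varepsilon_k\gamma n$;
\item $\sim_k$ has at most $c_kn$ classes;
\item the vertices of each class have distinct traces on $X_k$, and these traces
form a family with VC-dimension at most $d-k$.
\end{enumerate}
For $k=d$ the classes are singletons, so $\gamma\leq c_d/\varepsilon_d$ and the
lemma follows.

For $k=0$, take $X_0=X$ and let $Y_0$ be a single class containing one vertex for
each trace on $X$. Now assume that step $k<d$ is done. For $X'\subseteq X_k$, let
$\tau(X')$ be the number of classes into which $Y_k$ is divided by the relation
``$\sim_k$-equivalent and with the same trace on $X'$''. Let
$\theta=\varepsilon_k\gamma/2$, so that $\tau(X_k)=|Y_k|\geq2\theta n$. Starting
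from $X_k$, delete elements one at a time, as long as some deletion lowers $\tau$ by
at most $\theta$. Let $X'$ be the final set. By Lemma~\ref{lem:meet} and the choice
of $\gamma$,
\[
\theta n\leq\tau(X')\leq b\,(c_kn+\gamma|X'|+1)
\]
for a constant $b$. We may assume $\theta\geq2b(c_k+1)$, and then
$|X'|\geq\varepsilon_kn/(4b)$.

Let $Y'$ contain one vertex from each of the classes counted by $\tau(X')$. Define a
graph $H$ on $Y'$ by joining two $\sim_k$-equivalent vertices when their traces on
$X'$ differ in exactly one element, the \emph{label} of the edge. The number of
edges with label $x$ is $\tau(X')-\tau(X'\setminus\{x\})>\theta$. Thus
\[
|E(H)|\geq\theta|X'|\geq\varepsilon_k^2\gamma n/(8b).
\]
Let $h$ be the number of non-isolated vertices of $H$. Applying Lemma~\ref{lem:HLW}
in each $\sim_k$-class gives $|E(H)|\leq dh$. So at least $h/2$ vertices have degree
between $1$ and $4d$. Put each vertex of $Y'$ in a set $B$ independently with
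probability $p=1/(4d)$. Each of these vertices has exactly one $H$-neighbor in $B$
with probability at least $p(1-p)^{4d-1}\geq1/(12d)$. Fix $B$ so that at least
$|E(H)|/(24d^2)$ vertices $y$ have exactly one $H$-neighbor in $B$, and let
$\ell(y)$ be the label of the edge to this neighbor.

Divide these vertices into two groups according to whether $\varphi(y,\ell(y))$
holds, and let $Y_{k+1}$ be the larger group. Let $X_{k+1}=X'$, and let
$y\sim_{k+1}y'$ if $y\sim_ky'$ and $\ell(y)=\ell(y')$. The function $\ell$ is defined
by a fixed formula once $X'$, $Y'$ and $B$ are marked. Property (a) holds with
$\varepsilon_{k+1}=\varepsilon_k^2/(384bd^2)$. Property (b) follows from
Lemma~\ref{lem:meet}, because $\ell$ takes at most $n$ values.

For (c), consider a class of $\sim_{k+1}$, with label $x$. Its traces on $X'$ are
distinct by the choice of $Y'$. They all agree on $x$, so a set $S\subseteq X'$ that
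they shatter avoids $x$. Together with the traces of their $H$-neighbors in $B$,
which belong to the same $\sim_k$-class, they shatter $S\cup\{x\}$. Hence
$|S|\leq d-k-1$.
\qed\end{proof}

To control paths we need finer partitions than $\cP(Z)$. Let $\cP^0(Z)=\cP(Z)$. Two
vertices $u,u'$ are in the same class of $\cP^{s+1}(Z)$ if they are in the same
class of $\cP^s(Z)$ and, for every $B\in\cP^s(Z)$,
\[
B\cap N(u)=\emptyset\iff B\cap N(u')=\emptyset
\qquad\text{and}\qquad
B\subseteq N(u)\iff B\subseteq N(u').
\]
By induction on $s$, if $Z\subseteq Z'$ then $\cP^s(Z')$ refines $\cP^s(Z)$.

\begin{lemma}
\label{lem:deep}
For every $s$ there is a constant $c$ such that $|\cP^s(Z)|\leq c(|Z|+1)$ for all
$G\in\mathscr C$ and $Z\subseteq V(G)$.
\end{lemma}
\begin{proof}
The case $s=0$ is given by Lemma~\ref{lem:linear}. Once $Z$ is marked, the
equivalence relation of $\cP^s(Z)$ is defined by a formula depending only on $s$.
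Let $X$ contain one vertex of each class of $\cP^s(Z)$. Apply Lemma~\ref{lem:linear}
to $X$ and the formulas ``$x$ has a neighbor in the class of $y$'' and ``$x$ is
adjacent to every vertex in the class of $y$''. Each of the two conditions displayed
above thus defines an equivalence relation with $O(|\cP^s(Z)|)$ classes. Two
applications of Lemma~\ref{lem:meet} give $|\cP^{s+1}(Z)|=O(|\cP^s(Z)|)$.
\qed\end{proof}

\section{Hierarchies of vertex sets}
\label{sec:hier}
The next lemma provides the missing decomposition. Like the closure lemma of Drange
et al.\ \cite{Drange}, it is proved by repeatedly adding an offending vertex to a
set. Here all scales are closed at the same time. Small sets force vertices into
larger ones at a bounded rate, large sets force vertices into smaller ones at a very
low rate, and the process as a whole dies out.

\begin{lemma}
\label{lem:hier}
For every positive integer $c$ there is an integer $K$ with the following property.
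Let $G$ be a graph and $s\geq0$ an integer such that $|\cP^s(Z)|\leq c(|Z|+1)$ for
all $Z\subseteq V(G)$. Then there are sets
$V(G)=Z_0\supseteq Z_1\supseteq Z_2\supseteq\cdots$, eventually empty, and sets
$D_i(u)\subseteq V(G)$ such that, for all $i\geq0$ and $u\in V(G)$:
\begin{enumerate}[\rm (1)]
\item $D_i(u)$ is a union of classes of $\cP(Z_{i+1})$, it depends only on $i$ and
the trace $N(u)\cap Z_{i+1}$, and it is empty if this trace is empty;
\item the symmetric difference $N(u)\triangle D_i(u)$ meets at most $K$ classes of
$\cP^s(Z_i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M=15000c^4$, $q=4M^2$, $L=55cq^2$ and $K=qL$. We start with $Z_0=V(G)$ and
$Z_j=\emptyset$ for $j\geq1$, and we only add vertices. To \emph{insert a vertex at
level $j$} is to add it to $Z_1,\dots,Z_j$.

The following notions refer to the current sets. An \emph{$i$-atom} is a class of
$\cP^s(Z_i)$. Let $N_i$ be the number of $i$-atoms and $a_i(S)$ the number of
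$i$-atoms that meet a set $S$. These numbers never decrease. The index $i$ is
\emph{active} if $N_i>M$.

Each $Q\in\cP(Z_{i+2})$ is a union of $i$-atoms. Its \emph{$u$-sides} are
$Q\cap N(u)$ and $Q\setminus N(u)$. Let $m_i(u,Q)$ be the smaller of the values of
$a_i$ on the two $u$-sides, and let
\[
m_i(u)=\sum_{Q\in\cP(Z_{i+2})}m_i(u,Q).
\]
A $3$-element set $T\subseteq Q$ is \emph{good} for $Q$ (and $i$) if, for every
vertex $u$, the $u$-side of $Q$ containing at least two vertices of $T$ meets more
than $q$ $i$-atoms. A good triple remains good when the atoms are refined.

If $a=a_i(Q)\geq L$ then $Q$ has a good triple. Indeed, let $X\subseteq Q$ contain
one vertex of each $i$-atom in $Q$. The sides of $Q$ have at most $2c(a+1)$ distinct
intersections with $X$. A side that meets at most $q$ $i$-atoms contains at most $q$
vertices of $X$. So the number of triples in $X$ that are not good is at most
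$2c(a+1)\binom q2a\leq2cq^2a^2<(a/3)^3\leq\binom a3$.

We apply the following operations, in any order and for any active index $i$, as
long as one is possible.
\begin{enumerate}[\rm (A)]
\item If $m_i(u)>q$ for a vertex $u$, insert $u$ at level $i+2$.
\item If $Q\in\cP(Z_{i+2})$ is disjoint from $Z_{i+1}$, insert a vertex of $Q$ at
level $i+1$.
\item If $Q\in\cP(Z_{i+2})$ has $a_i(Q)\geq L$ and has no good triple contained in
$Z_{i+1}$, insert a good triple for $Q$ at level $i+1$.
\end{enumerate}
Each operation enlarges some $Z_j$; for (A), note that $m_i(u)=0$ when
$u\in Z_{i+2}$.

\medskip\noindent\emph{The process stops.}
Consider any moment of the process, and let $z_j=|Z_j|$. If $i$ is not active, no
operation with index $i$ has been performed. Suppose that $i$ is active. Then
$z_i\geq1$, since $N_i>c$, and so $M<N_i\leq2cz_i$.

To count the operations (A) with index $i$, let
\[
\Psi_i=\sum_{Q\in\cP(Z_{i+2})}\sqrt{a_i(Q)}\leq N_i.
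\]
By subadditivity of the square root, $\Psi_i$ never decreases. Inserting $u$ at
level $i+2$ replaces each class $Q$ by its non-empty $u$-sides. If these sides met
$m'\leq m''$ $i$-atoms before the insertion, the contribution of $Q$ grows by at
least $\sqrt{m'}+\sqrt{m''}-\sqrt{m'+m''}\geq\frac12\sqrt{m'}$. Hence an operation
(A) raises $\Psi_i$ by at least $\frac12\sqrt{m_i(u)}>M$. There have thus been at
most $N_i/M\leq2cz_i/M$ of them.

The sets that have so far been classes of $\cP(Z_{i+2})$ form a laminar family with
at most $2|\cP(Z_{i+2})|$ members. Each of them has been treated at most once by (B)
and at most once by (C) with index $i$. So these operations have inserted at most
\[
8|\cP(Z_{i+2})|\leq8cz_{i+2}+8c\leq8cz_{i+2}+16c^2z_i/M
\]
vertices.

For $j\geq2$, a vertex of $Z_j\setminus Z_{j+1}$ was inserted by (A) with index
$j-2$, or by (B) or (C) with index $j-1$. As $z_{j-1}\leq z_{j-2}$, we obtain
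\begin{equation}
\label{eq:rec}
z_j\leq9c\,z_{j+1}+\frac{18c^2}{M}\,z_{j-2}\qquad(j\geq2).
\end{equation}
Let $\lambda=1/(20c)$. Only finitely many $z_j$ are non-zero, so $z_j/\lambda^j$ has
a positive maximum. If it were attained at some $j\geq2$, then \eqref{eq:rec} would
give
\[
1\leq9c\lambda+\frac{18c^2}{M\lambda^2}=0.45+0.48,
\]
which is false. Therefore $z_j\leq\lambda^{j-1}|V(G)|$ for all $j$, at every moment.
It follows that the process stops and that the sets $Z_j$ are eventually empty.

\medskip\noindent\emph{The sets $D_i(u)$.}
Consider the final state. If $i$ is not active, let $D_i(u)=\emptyset$; then (2)
holds because $N_i\leq M\leq K$. If $i$ is active, choose for each
$Q\in\cP(Z_{i+2})$ a set $T_Q\subseteq Q\cap Z_{i+1}$, which is a good triple if
$a_i(Q)\geq L$ and a single vertex otherwise. Let $D_i(u)$ be the union of the
classes $Q$ such that $u$ is adjacent to more than half of $T_Q$. Then (1) holds.

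The intersection of $N(u)\triangle D_i(u)$ with $Q$ is the $u$-side of $Q$ that
contains less than half of $T_Q$. It is empty when $m_i(u,Q)=0$. As $m_i(u)\leq q$,
it is non-empty for at most $q$ classes $Q$. If $a_i(Q)<L$, it meets fewer than $L$
$i$-atoms. Otherwise the opposite side meets more than $q$ $i$-atoms, so this side
meets $m_i(u,Q)\leq q$ of them. This proves (2).
\qed\end{proof}

\section{$\chi$-bounded classes of graphs}
\label{sec:chi}
As in \cite{TWW3,BG}, we divide the graph into parts that have a common neighbor,
and we color the quotient. Let $G$ be a graph without isolated vertices, with a
linear order on $V(G)$. Let $o(u)$ be the smallest neighbor of $u$, and let
\[
O(u)=\{o(v)\mid v\in N(u),\ o(v)\leq o(u)\}.
\]
The \emph{quotient} of $G$ has vertex set $o(V(G))$ and an edge $o(u)o(v)$ for each
edge $uv$ of $G$ with $o(u)\neq o(v)$.

\begin{lemma}
\label{lem:order}
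For every transduction-sparse class $\mathscr C$ there is a constant $K$ such that
each $G\in\mathscr C$ without isolated vertices has a linear order with
$|O(u)|\leq K$ for all $u$.
\end{lemma}
\begin{proof}
Apply Lemmas~\ref{lem:deep} and~\ref{lem:hier} with $s=0$, and order $V(G)$ so that
each $Z_i$ is an initial segment. Given $u$, let $i$ be the largest index with
$N(u)\cap Z_i\neq\emptyset$. Then $D_i(u)=\emptyset$, so $N(u)$ meets at most $K$
classes of $\cP(Z_i)$. If $o(v)\leq o(u)$ then $o(v)\in Z_i$, and $o(v)$ is
determined by the class of $v$ in $\cP(Z_i)$.
\qed\end{proof}

\begin{lemma}
\label{lem:quot}
For every transduction-sparse class $\mathscr C$ and every $K$ there is an integer
$C$ such that the following holds. If $G\in\mathscr C$ has no isolated vertices and
is ordered so that $|O(u)|\leq K$ for all $u$, then its quotient $H$ is
$(C-1)$-degenerate.
\end{lemma}
\begin{proof}
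Let $W\subseteq V(H)$ be non-empty. For each edge $zz'$ of $H[W]$, with $z'<z$, fix
an edge $uv$ of $G$ with $o(u)=z$ and $o(v)=z'$. Call $u$ its \emph{tail} and $v$
its \emph{head}. Partition $W$ uniformly at random into $W_1,W_2,W_3$. The edge
$zz'$ is \emph{clean} if $z\in W_1$, $z'\in W_2$, and all other elements of
$W\cap(O(u)\cup O(v))$ are in $W_3$. This has probability at least $3^{-2K-2}$. Fix
a partition for which at least this fraction of the edges is clean, and let $T$ be
the set of heads of clean edges. For $w\in T$ we have $o(w)\in W_2$. We also have
$O(w)\cap W_1=\emptyset$, since the elements of $O(w)$ are at most $o(w)$ and so
differ from the larger end of the corresponding clean edge.

Let $zz'$ be clean, with tail $u$. We claim that $o(w)=z'$ for every
$w\in T\cap N(u)$. If $o(w)>z$ then $z\in O(w)\cap W_1$, which is impossible. So
$o(w)\in O(u)\cap W_2=\{z'\}$.

Mark $W_1$, $W_2$ and $T$, and consider the formula
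\[
\varphi(x,y):=\bigl(y\in W_1\wedge E(x,y)\bigr)\vee
\bigl(y\in W_2\wedge\exists w\,(w\in T\wedge E(x,w)\wedge E(w,y))\bigr).
\]
In the $\varphi$-trace of $u$ on $W$, the smallest element of $W_1$ is $z$. By the
claim, the smallest element of $W_2$ is $z'$. So distinct clean edges give distinct
$\varphi$-traces on $W$. By Lemma~\ref{lem:linear}, the graph $H[W]$ has at most
$3^{2K+2}c\,|W|$ edges, where $c$ is a constant.
\qed\end{proof}

\begin{potchi}
A class with bounded flip-width satisfies \eqref{m:itm}; this is checked, without
using the present theorem, at the start of the proof of Theorem~\ref{thm:main}. So
let $\mathscr C$ be transduction-sparse. We may assume that it is hereditary. Let
$K$ and $C$ be given by Lemmas~\ref{lem:order} and~\ref{lem:quot}.

We use induction on $\omega(G)$, the case $\omega(G)=1$ being trivial. If
$\omega(G)\geq2$, we may delete the isolated vertices. Order $G$ as in
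Lemma~\ref{lem:order}, color its quotient properly with $C$ colors, and give each
vertex $u$ the color of $o(u)$. Two adjacent vertices with the same color have the
same value of $o$. Hence each monochromatic clique has a common neighbor. So each of
the $C$ color classes induces a graph with clique number less than $\omega(G)$,
which is $C^{\,\omega(G)-2}$-colorable by induction.
\qed\end{potchi}

\section{Classes of graphs with bounded flip-width}
\label{sec:fw}
Let $E(u,v)\in\{0,1\}$ denote adjacency in $G$, with $E(u,u)=0$. For a partition
$\mathcal M$ of $V(G)$, an \emph{$\mathcal M$-pattern} is a function
$f\colon V(G)^2\to\{0,1\}$ that is constant on $A\times B$ for all
$A,B\in\mathcal M$. We write $f(A,B)$ for this value and put
\[
N_f(u)=\{v\mid E(u,v)\neq f(u,v)\}.
\]
If $f$ is symmetric, it defines a flip $G\oplus f$ of $G$, in which the neighborhood
of $u$ is $N_f(u)\setminus\{u\}$. The patterns given by Lemma~\ref{lem:hier} need
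not be symmetric, and we first repair this.

\begin{lemma}
\label{lem:sym}
Let $\mathcal A$ be a partition of $V(G)$ that refines $\mathcal M$, and let $g$ be
an $\mathcal M$-pattern such that each $N_g(u)$ meets at most $K$ classes of
$\mathcal A$. Then there is a symmetric $\mathcal M$-pattern $f$ such that each
$N_f(u)$ meets at most $K+4K^2$ classes of $\mathcal A$. If $g$ is symmetric we can
take $f=g$.
\end{lemma}
\begin{proof}
Let $X$ contain one vertex of each class of $\mathcal A$, and let $X_A=X\cap A$ for
$A\in\mathcal M$. If $g(A,B)=g(B,A)$, let $f$ take this value on $(A,B)$ and
$(B,A)$. Otherwise, each pair $(u,v)\in A\times B$ satisfies exactly one of
$v\in N_g(u)$ and $u\in N_g(v)$. Name the two classes so that $v\in N_g(u)$ for at
least half of the pairs in $X_A\times X_B$. Write $A\to B$ and let
$f(A,B)=f(B,A)=g(B,A)$.

If $A\to B$ then $N_g(u)$ contains at least half of $X_B$ for some $u\in X_A$, so
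$|X_B|\leq2K$. For a fixed $A$, at most $K|X_A|$ pairs $(u,v)\in X_A\times X$ satisfy
$v\in N_g(u)$, and each $B$ with $A\to B$ accounts for at least $|X_A|/2$ of them.
So there are at most $2K$ such classes $B$. Finally, for $u\in A$, the set $N_f(u)$
is contained in the union of $N_g(u)$ and these classes.
\qed\end{proof}

\begin{lemma}
\label{lem:ball}
Let $1\leq t\leq s$, and let $f$ be a $\cP(Z)$-pattern such that each $N_f(u)$ meets
at most $K$ classes of $\cP^s(Z)$. If a set $S$ meets at most $h$ classes of
$\cP^t(Z)$, then $S\cup\bigcup_{u\in S}N_f(u)$ meets at most $h(K+1)$ classes of
$\cP^{t-1}(Z)$.
\end{lemma}
\begin{proof}
Let $A\in\cP^t(Z)$ and $B\in\cP^{t-1}(Z)$. The pattern $f$ is constant on
$A\times B$. For $u\in A$, the set $N_f(u)$ meets $B$ if and only if
$B\cap N(u)\neq\emptyset$ (when the constant is $0$) or $B\not\subseteq N(u)$ (when
it is $1$). By the definition of $\cP^t(Z)$, this does not depend on $u\in A$. So
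all the sets $N_f(u)$ with $u\in A$ meet the same classes of $\cP^{t-1}(Z)$, and
there are at most $K$ of these.
\qed\end{proof}

The flipper's strategy below imitates a flip with many parts only near the runner.
This device is the one used in \cite{DT} to bound flip-width by merge-width.

\begin{lemma}
\label{lem:fw}
Every transduction-sparse class has bounded flip-width.
\end{lemma}
\begin{proof}
Fix $r\geq1$ and a graph $G$ in the class. Apply Lemmas~\ref{lem:deep}
and~\ref{lem:hier} with $s=2r$, and let $K'=K+4K^2$. For $i\geq0$, the indicator
function of ``$v\in D_i(u)$'' is a $\cP(Z_{i+1})$-pattern. By Lemma~\ref{lem:sym}
there is a symmetric $\cP(Z_{i+1})$-pattern $f_{i+1}$ such that each
$N_{f_{i+1}}(u)$ meets at most $K'$ classes of $\cP^{2r}(Z_i)$. Let $f_0=E$, which
is a $\cP(Z_0)$-pattern because $Z_0=V(G)$. Let $F_i=G\oplus f_i$. Then $F_0$ has no
edges. If $Z_m=\emptyset$ then $f_m=0$, so $F_m=G$.

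As the sets $Z_i$ are nested, both $f_i$ and $f_{i+1}$ satisfy the hypothesis of
Lemma~\ref{lem:ball} with $Z=Z_i$, $s=2r$ and $K'$ in place of $K$. For a vertex
$v$, let $B_{i+1}(v)$ be the ball of radius $r$ around $v$ in $F_{i+1}$, and let
\[
S_i(v)=\bigcup_{w\in B_{i+1}(v)}B_i(w),
\]
where $B_i(w)$ is the ball of radius $r$ around $w$ in $F_i$. Starting from $\{v\}$,
apply Lemma~\ref{lem:ball} $r$ times with $f_{i+1}$ and then $r$ times with $f_i$.
This shows that $S_i(v)$ meets at most $h=(K'+1)^{2r}$ classes of $\cP(Z_i)$.

For $i=m,m-1,\dots,0$, the flipper maintains the following invariant: if the runner
is at $v$, the current graph agrees with $F_i$ on every pair that has an end in
$B_i(v)$. It holds initially, since $F_m=G$. Suppose it holds for $i+1$. Then the
runner's next vertex will lie in $B_{i+1}(v)$. Let $A_1,\dots,A_{h'}$, with
$h'\leq h$, be the classes of $\cP(Z_i)$ that meet $S_i(v)$. Group the vertices $y$
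outside these classes according to the values of $f_i$ on
$A_1\times\{y\},\dots,A_{h'}\times\{y\}$. Using the classes $A_j$ and these groups,
the flipper announces an $(h+2^h)$-flip of $G$ that agrees with $F_i$ on every pair
with an end in $S_i(v)$. The runner moves to some $w\in B_{i+1}(v)$, and
$B_i(w)\subseteq S_i(v)$. So the invariant holds for $i$.

For $i=0$ the invariant says that the runner is isolated. The width $h+2^h$ depends
only on the class and on $r$.
\qed\end{proof}

We can now complete the circle of implications.

\begin{potmain}
\eqref{m:fw}$\Rightarrow$\eqref{m:be} is Lemma~\ref{lem:Tor}.

\eqref{m:be}$\Rightarrow$\eqref{m:itm}: Let $\mathscr D$ be a transduction of
$\mathscr C$. The graphs $H^{(1)}$ with $H\in\ITM_1^e(\mathscr D)$ form a
transduction of $\mathscr C$ with no $K_{2,2}$ subgraph. This class has bounded
expansion, so $\ad(H)$ is bounded.

\eqref{m:itm}$\Rightarrow$\eqref{m:fw} is Lemma~\ref{lem:fw}.

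\eqref{m:itm}$\Leftrightarrow$\eqref{m:lin}: One direction follows from
Lemma~\ref{lem:linear}. For the other, note that the subdivision vertices of an
induced copy of $H^{(1)}$ have $|E(H)|$ distinct traces on its $|V(H)|$ branch
vertices.

\eqref{m:itm}$\Rightarrow$\eqref{m:chi}: Apply Theorem~\ref{thm:chi} to the
hereditary closure of a transduction of $\mathscr C$, which is transduction-sparse.

\eqref{m:chi}$\Rightarrow$\eqref{m:itm}: We argue as in \cite{JNO}. Suppose that
$\mathscr E=\ITM_1^e(\mathscr D)$ has unbounded average degree for a transduction
$\mathscr D$ of $\mathscr C$. The classes $\mathscr E$ and
$\mathscr E'=\ITM_1^e(\mathscr E)$ are monotone transductions of $\mathscr C$. By the
first part of Lemma~\ref{lem:DR}, the class $\mathscr E'$ has unbounded chromatic
number. By the second part it is not $\chi$-bounded.

\eqref{m:chi}$\Leftrightarrow$\eqref{m:chip}: This follows from Lemma~\ref{lem:JNO},
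because the hereditary closure of a transduction $\mathscr D$ of $\mathscr C$ and
the classes $\ITM_r^e(\mathscr D)$ are transductions of $\mathscr C$.
\qed\end{potmain}

\section{Examples}
\label{sec:ex}
\subsection{Coloring without a decomposition}
The coloring procedures of \cite{TWW3,BG} take a contraction sequence or a merge
sequence as input. Ours needs only the graph.

\begin{proposition}
For every class $\mathscr C$ with bounded flip-width there are a constant $C$ and a
polynomial time algorithm that properly colors any given $G\in\mathscr C$ with at
most $C^{\,\omega(G)-1}$ colors.
\end{proposition}
\begin{proof}
The process of Lemma~\ref{lem:hier}, with $s=0$, performs at most
$\sum_{j\geq1}|Z_j|\leq2|V(G)|$ operations. Each can be found in polynomial time, a
good triple by exhaustive search. The degenerate quotient is colored greedily. The
algorithm then recurses on the color classes, as in the proof of
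Theorem~\ref{thm:chi}. The recursion has depth at most $\omega(G)$, and the
instances at each depth are vertex-disjoint.
\qed\end{proof}

\subsection{Scott's conjecture up to transductions}
Scott \cite{Scott} conjectured that a hereditary class that is not $\chi$-bounded
contains a subdivision of every graph. This is false \cite{Pawlik}, but it becomes
true after one transduction.

\begin{proposition}
\label{prop:scott}
If $\mathscr C$ is not $\chi$-bounded, or more generally has unbounded flip-width,
then some monotone transduction of $\mathscr C$ contains a subdivision of every
graph. It also contains graphs with arbitrarily large average degree and no
$4$-cycle.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:main}, the monotone class $\ITM_1^e(\mathscr D)$ has unbounded
average degree for some transduction $\mathscr D$ of $\mathscr C$. Large average
degree forces a subdivision of any given graph \cite{Mader}, and a subgraph with
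large average degree and no $4$-cycle \cite{KO}.
\qed\end{proof}

\section{Conclusion}
Bounded expansion asks for a density bound at every depth. Under transductions these
conditions collapse to a single one. By Theorem~\ref{thm:main} and
Proposition~\ref{prop:scott}, a class has bounded flip-width if and only if each of
its transductions without $4$-cycles has bounded average degree.

The flips $F_i$ in Lemma~\ref{lem:fw} come from nested partitions, as in a merge
sequence \cite{DT}. Merge-width, however, measures balls in the union
$F_0\cup\dots\cup F_i$, which our argument does not control. So we do not decide
whether bounded flip-width implies bounded merge-width. Nor do we know whether the
binding function in Theorem~\ref{thm:chi} can be made polynomial.

Finally, Lemma~\ref{lem:order} uses only the neighborhood complexity of $G$ itself,
and Lemma~\ref{lem:quot} uses that of a single further formula. This suggests the
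following question.

\begin{problem}
Is every class with linear neighborhood complexity $\chi$-bounded?
\end{problem}

\end{document}
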